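# Pathwise uniqueness implies comparison: Bellman–Isaacs equations of nonlinear filtering on Wasserstein space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove comparison, existence and uniqueness for viscosity solutions of the Bellman–Isaacs equations associated with the controlled Kushner–Stratonovich equation on $\mathcal P_p(\mathbb R^d)$, $p\ge2$. The coefficients are only Lipschitz and may be degenerate. All of them may depend on the state, the conditional law and the controls. The proof rests on a general theorem: on a compact state space of any dimension, pathwise uniqueness for a controlled diffusion implies comparison for every Isaacs equation built from it.

## 1. Introduction

Consider a signal with drift $b$, private noise coefficient $\sigma$ and correlated noise coefficient $\gamma$, observed through a function $h$. Its filter solves the Kushner–Stratonovich equation
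$$d\pi_t(\theta)=\pi_t(\mathcal A\theta)\,dt+\pi_t\big((h-\pi_t(h))\theta+\gamma^\top\nabla\theta\big)\cdot dW_t,$$
where $\mathcal A\theta=b\cdot\nabla\theta+\frac12(\sigma\sigma^\top+\gamma\gamma^\top):D^2\theta$.

**Known results.**

- Martini [19] proved comparison for the *linear* backward Kolmogorov equation of this process. He assumes bounded coefficients, nondegenerate $\sigma$, and a filter supported in a fixed compact set.
- Bellman equations of filtering were solved in Hilbert spaces of densities by Gozzi and Święch [13], and through a Hilbert-space lift by Bandini, Cosso, Fuhrman and Pham [1].
- On Wasserstein space, Bayraktar, Ekren and Zhang [2], the same authors with He [3], and Daudin, Jackson and Seeger [9] treat nonlinear equations with $h=0$ and $\gamma$ independent of the state.
- Bayraktar, Ekren, He and Zhang [4] allow state- and law-dependent common noise. Their comparison theorem concerns $d=1$, one fixed smooth noise direction $\gamma(x,\mu)$, $h=0$, and bounded $\mathcal W_1$-semicontinuous functions. They also explain how their change of variables applies to Zakai-type Kolmogorov equations.
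- Wan and Xiong [23] prove comparison for the stationary Bellman (one-player) equation of the controlled Kushner–Stratonovich equation.

Comparison for filtering equations, and an abstract comparison principle for such state spaces, appear among the open problems in [20, §9].

**What is new.** Theorem 1 gives well-posedness with all the following features at once.

1. The Hamiltonian is fully nonlinear and need not be convex or concave.
2. The dimension is arbitrary, and $b,\sigma,\gamma,h$ all depend on the state, the law and the control.
3. The coefficients are only Lipschitz. No ellipticity or compact support is assumed, and $b,\sigma,h$ may grow linearly.
4. Sub- and supersolutions are only $\mathcal W_p$-semicontinuous and may be unbounded.

To my knowledge, this is the first comparison principle on Wasserstein space for Isaacs equations of the Kushner–Stratonovich filter. Even for $h=0$, it removes for Bellman–Isaacs equations the restrictions of [4] to one dimension, one noise direction and smooth $\gamma$. The abstract criterion, Theorem 2(a), also appears to be new. Hamiltonians that optimize over arbitrary non-Lipschitz feedback fields are not covered.

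**Method.** We do not write down a penalty for doubling variables. We obtain one from the Hahn–Banach theorem, applying convex duality in the style of Fleming and Vermes [12] to two synchronously coupled copies of the filter. This penalty depends on finitely many moments, so the finite-dimensional Crandall–Ishii lemma applies. Couplings in comparison proofs are developed in [10], and reduction to finitely many variables by partial maximization goes back to Lions [17]. Costantini and Kurtz [6] proved an implication in the opposite direction, from comparison to uniqueness in law.

## 2. Results

### 2.1 The filtering equation

Fix $T>0$, $p\ge2$ and a nonempty closed set $\mathbb X\subset\mathbb R^d$. Put
$$\langle x\rangle=\sqrt{1+|x|^2},\qquad V=\langle x\rangle^p,\qquad S=\mathcal P_p(\mathbb X),\qquad S_N=\{\mu\in S:\mu(V)\le N\}.$$
The space $S$ carries the Wasserstein distance $\mathcal W_p$ unless stated otherwise. Each $S_N$ is compact for $\mathcal W_1$. For a function $f(t,\mu)$, we write $f\le o(V)$ if $\sup(f-\kappa\mu(V))<\infty$ for every $\kappa>0$.

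**(A)** $A$ is a compact metric space. The maps $b,\sigma,\gamma,h$ are continuous on $[0,T]\times\mathbb R^d\times\mathcal P_1(\mathbb R^d)\times A$, with values in $\mathbb R^d,\mathbb R^{d\times m},\mathbb R^{d\times m},\mathbb R^m$. Each of them satisfies
$$|c(t,x,\mu,a)-c(t,y,\nu,a)|\le K\big(|x-y|+\mathcal W_1(\mu,\nu)\big).$$
Either $\gamma$ is bounded or $h\equiv0$.

For smooth $w$ let $\|w\|=\max_{l\le2}\sup_x\langle x\rangle^{l-p}|D^lw(x)|$. A *test function* is an expression
$$\varphi(t,\mu)=F(t,\mu(\theta_1),\dots,\mu(\theta_n))+\sum_{l=1}^{n'}c_l(t)\mu(w_l),$$
with $F,c_l$ smooth, $\theta_i\in C_c^\infty(\mathbb R^d)$ and $\|w_l\|<\infty$. It is *cylindrical* if the sum is absent. With coefficients evaluated at $(t,\cdot,\mu,a)$, set $\Sigma^a\theta=\mu((h-\mu(h))\theta+\gamma^\top\nabla\theta)$ and
$$\mathcal L^a\varphi=\sum_i\partial_iF\,\mu(\mathcal A^a\theta_i)+\frac12\sum_{i,j}\partial_{ij}F\;\Sigma^a\theta_i\cdot\Sigma^a\theta_j+\sum_lc_l\,\mu(\mathcal A^aw_l).$$
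This is the operator of [19]. We write $\mathcal L\varphi(t,\mu)\in C(A)$ for the function $a\mapsto\mathcal L^a\varphi(t,\mu)$. It is continuous in $(t,\mu)$, and $\mathcal W_1$-continuous when $\varphi$ is cylindrical. Linear growth and Hölder's inequality give
$$|\mu(\mathcal A^aw)|\le C_0\|w\|\mu(V),\qquad|\partial_t\varphi|+|\mathcal L^a\varphi|\le C_\varphi\,\mu(V).\tag{1}$$

We study
$$\partial_tu+H(t,\mu,u,\mathcal Lu)=0\ \text{ on }[0,T)\times S,\qquad u(T,\cdot)=g.\tag{2}$$

**(H)** The function $g$ is $\mathcal W_1$-continuous on each $S_N$. For each $N$ there is a modulus $\omega_N$ such that, for $\mu,\nu\in S_N$ and $\xi,\xi'\in C(A)$,
$$H(t,\mu,r,\xi)-H(s,\nu,r',\xi')\le\max_A(\xi-\xi')^++K(r'-r)^++\omega_N\big(|t-s|+\mathcal W_1(\mu,\nu)\big).\tag{3}$$

The main example is the Isaacs Hamiltonian
$$H=\sup_{a_1\in A_1}\inf_{a_2\in A_2}\{\xi(a_1,a_2)+f(t,\mu,a_1,a_2)\},$$
where $A=A_1\times A_2$ and $f$ is continuous on each $[0,T]\times(S_N,\mathcal W_1)\times A$. Martini's equation is the case where $A$ is a point and $H=\xi$.

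For $y=(t,\mu)$ put $\mathcal E[\varphi](y,r)=\partial_t\varphi(y)+H(y,r,\mathcal L\varphi(y))$. A function $u$ satisfies the *subsolution inequality* at $y$ if $\mathcal E[\varphi](y,u(y))\ge0$ whenever $t<T$ and $u-\varphi$ has a global maximum at $y$. The *supersolution inequality* uses minima and the opposite sign.

A *subsolution* is an upper semicontinuous $u:[0,T]\times S\to\mathbb R$ that satisfies the subsolution inequality everywhere, with $u\le o(V)$ and $u(T,\cdot)\le g$. A function $v$ is a *supersolution* if $-v$ is a subsolution for the data $-H(t,\mu,-r,-\xi)$ and $-g$, which again satisfy (H). A *solution* is both. Comparison for this definition implies comparison for any definition with more test functions or with local extrema.

**Theorem 1.** *Assume (A) and (H).*

1. *If $u$ is a subsolution and $v$ a supersolution of (2), then $u\le v$.*
2. *Every solution is continuous on each $[0,T]\times(S_N,\mathcal W_1)$.*
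3. *If $\mathbb X=\mathbb R^d$ and $|g|+|H(\cdot,\cdot,0,0)|\le o(V)$, then (2) has exactly one solution.*

Taking $p>2$ covers, for example, correlated Kalman–Bucy models with quadratic costs and compact control sets.

Part 1 also gives comparison for bounded sub- and supersolutions of the stationary equation $\lambda u=H_0(\mu,\mathcal Lu)$, with $\lambda>0$ and time-independent data. Apply it with $H=H_0-\lambda r$ and $g=\inf v$ to the functions $u-(\sup u-\inf v)e^{-\lambda(T-t)}$ and $v$, and let $T\to\infty$.

### 2.2 The abstract criterion

Let $E\subset\mathbb R^{\mathbb N}$ be compact, with a compatible metric $\mathsf d$. For $i\in\mathbb N$, let $\beta_i$ and $\Sigma_i$ be continuous on $[0,T]\times E\times A$, with values in $\mathbb R$ and $\mathbb R^m$. Test functions are now the smooth functions of $t$ and finitely many coordinates, and
$$\mathcal L^a\psi=\sum_i\beta_i\partial_i\psi+\frac12\sum_{i,j}\Sigma_i\cdot\Sigma_j\,\partial_{ij}\psi.$$

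Let $\mathsf H=L^2([0,1];\mathbb R^m)$. A *relaxed solution* consists of a filtered probability space, a cylindrical Brownian motion $W$ on $\mathsf H$, a predictable $A$-valued field $(\alpha_t(r))_{r\in[0,1]}$, and a continuous adapted $E$-valued process $Z$ such that
$$dZ^i_t=\int_0^1\beta_i(t,Z_t,\alpha_t(r))\,dr\,dt+\Sigma_i(t,Z_t,\alpha_t(\cdot))\cdot dW_t.$$
Let $A^\dagger$ be $A$ with an isolated point $\dagger$ added, at which all coefficients vanish.

**(PU)** Two relaxed solutions with control set $A^\dagger$, the same deterministic initial point, and the same $(W,\alpha)$ on the same filtered space coincide.

Existence of solutions is not assumed.

**Theorem 2.** *Let $u$ and $-v$ be upper semicontinuous real functions on $[0,T]\times E$.*

**(a)** *Assume (PU), and let $H$ satisfy (3) on $(E,\mathsf d)$ with a modulus $\omega$. Let $M>0$, $u\le M$ and $v\ge-M$. Suppose that $u$ satisfies the subsolution inequality where $u>-M$, and $v$ the supersolution inequality where $v<M$. If $u(T,\cdot)\le v(T,\cdot)$, then $u\le v$.*

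**(b)** *Let $A$ be a point and $H=\xi$. Instead of (PU), assume that the law of $Z_T$ is determined by the starting time and point. If $u,v$ satisfy their inequalities everywhere and $u(T,\cdot)\le g\le v(T,\cdot)$ with $g\in C(E)$, then $u\le v$.*

Uniqueness in law holds under Martini's hypotheses [18, 19]. So part (b) recovers his theorem for every continuous $h$, Lipschitz or not. Continuity of $h$ is implicit in [19], where the generator takes values in continuous functions.

## 3. Proof of Theorem 2

We use three published results.

- **Superposition** ([11, Thm 2.6], [22, Thm 2.5]). A weakly continuous curve of probability measures on $\mathbb R^n$ that solves a Fokker–Planck equation with bounded Borel coefficients is the curve of marginals of a solution of the corresponding martingale problem.
- **Representation** ([8, Thm 8.2]). A continuous square-integrable Hilbert-valued martingale starting at $0$, with quadratic variation $\int\Phi\Phi^*dt$ for a predictable Hilbert–Schmidt process $\Phi$, equals $\int\Phi\,dW$ for a cylindrical Brownian motion $W$ on an extension of the space.
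- **Crandall–Ishii lemma** ([7, Thm 3.2]). Let $U_1,-U_2$ be upper semicontinuous on a compact $\mathcal O\subset\mathbb R^n$, and let $\Theta$ be smooth. At a maximum point of $U_1(y)-U_2(y')-\Theta(y,y')$, for every $\varepsilon>0$ there are matrices $X,Y$ with $(D_y\Theta,X)\in\bar J^{2,+}_{\mathcal O}U_1$, $(-D_{y'}\Theta,Y)\in\bar J^{2,-}_{\mathcal O}U_2$ and $\operatorname{diag}(X,-Y)\le D^2\Theta+\varepsilon\,\mathrm{Id}$.

**Lemma 3.** *Let $\Gamma\in C(E)$, $z_0\in E$ and $c\in\mathbb R$. Suppose that $\mathbb E\,\Gamma(Z_T)<c$ for every relaxed solution with $Z_0=z_0$. Then some test function $\psi$ satisfies*
$$\partial_t\psi+\mathcal L^a\psi<0\ \text{ on }[0,T]\times E\times A,\qquad\psi(T,\cdot)>\Gamma\ \text{ on }E,\qquad\psi(0,z_0)<c.$$

*Proof.* Suppose not. The triples $(-\partial_t\psi-\mathcal L\psi,\ \psi(T,\cdot)-\Gamma,\ c-\psi(0,z_0))$ form an affine subspace of $C([0,T]\times E\times A)\times C(E)\times\mathbb R$. It misses the open cone of strictly positive elements. By the Hahn–Banach and Riesz theorems, there is a nonzero nonnegative functional $(\mathfrak m,\mathfrak m_T,\lambda)$ that is $\le0$ on this subspace. Its linear part in $\psi$ must vanish, so
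$$\int\psi(T,\cdot)\,d\mathfrak m_T-\lambda\psi(0,z_0)=\int(\partial_t\psi+\mathcal L^a\psi)\,d\mathfrak m,\qquad\int\Gamma\,d\mathfrak m_T\ge\lambda c.\tag{4}$$
Taking $\psi=1$ and $\psi=t$ shows that $\mathfrak m_T$ and $\mathfrak m$ have masses $\lambda$ and $\lambda T$. Hence $\lambda>0$, and we normalize $\lambda=1$.

Functions of $t$ alone show that the time marginal of $\mathfrak m$ is Lebesgue measure. Write $\mathfrak m=dt\,\mathfrak m_t(dz)\,q_{t,z}(da)$ and $\bar{\mathcal L}=\int\mathcal L^a\,q_{t,z}(da)$. By (4), each cylindrical $f(z)$ satisfies
$$\mathfrak m_t(f)=f(z_0)+\int_0^t\mathfrak m_s(\bar{\mathcal L}f)\,ds$$
for almost every $t$ and for $t=T$. Countably many such $f$ are dense in $C(E)$. So we may choose $\mathfrak m_t$ weakly continuous, with the identity valid for all $t$.

The projection of $\mathfrak m_t$ to the first $n$ coordinates solves a Fokker–Planck equation. Its operator $\bar{\mathcal L}_n$ is obtained by conditioning the coefficients of $\bar{\mathcal L}$ on $(t,z_1,\dots,z_n)$ under $dt\,\mathfrak m_t$. Superposition gives a law $P_n$, which we regard as a law on $C([0,T])^{\mathbb N}$ by adding zero coordinates. Each coordinate has coefficients bounded uniformly in $n$, so $(P_n)$ is tight. A limit point $P$ has marginals $\mathfrak m_t$, and therefore its paths lie in $E$.

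Let $f$ be bounded and cylindrical. Choose a bounded continuous cylindrical $G$ within $\varepsilon$ of $\bar{\mathcal L}f$ in $L^1(dt\,\mathfrak m_t)$. For large $n$, $G$ is also within $\varepsilon$ of $\bar{\mathcal L}_nf$, because conditional expectation is a contraction. We can thus replace $\bar{\mathcal L}_nf$ by $G$ in the martingale identities for $P_n$, pass to the limit, and replace $G$ by $\bar{\mathcal L}f$, with total error at most $2\varepsilon$. Hence $P$ solves the martingale problem for $\bar{\mathcal L}$.

Choose a Borel map $\alpha(t,z,r)$ that sends Lebesgue measure in $r$ to $q_{t,z}$. The martingale parts of the coordinates have brackets $\int\langle\Sigma_i,\Sigma_j\rangle_{\mathsf H}\,dt$, evaluated at $(t,Z_t,\alpha(t,Z_t,\cdot))$. After multiplication by small positive constants they form an $\ell^2$-valued martingale. The representation theorem makes $Z$ a relaxed solution. By (4), $\mathbb E\,\Gamma(Z_T)\ge c$, a contradiction. ∎

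**Proof of (a).** Suppose that $u(t_0,z_0)-v(t_0,z_0)>\eta(T+2)$ for some $\eta>0$. By compactness and semicontinuity, there is $\rho>0$ with
$$\omega(2\rho)<\eta,\qquad u(T,z)-v(T,z')<\eta\ \text{ whenever }\mathsf d(z,z')\le\rho.\tag{5}$$

*The penalty.* On $E\times E$, consider two copies of the system driven by the same noise and the same $A^\dagger$-valued control. Call the generator $\mathbb L^a$. By (PU), solutions starting at $(z_0,z_0)$ stay on the diagonal. Apply Lemma 3 with $\Gamma=2M\mathsf d/\rho$ and $c=\eta$. Since $\mathbb L^\dagger=0$, the resulting function $\Psi(t,z,z')$ decreases in $t$. Thus, on $[0,T]\times E\times E$,
$$\partial_t\Psi+\max_A(\mathbb L^a\Psi)^+<0,\qquad\Psi\ge\frac{2M}{\rho}\,\mathsf d,\qquad\Psi(t_0,z_0,z_0)<\eta.\tag{6}$$

*Doubling.* Put $\Theta=\Psi(t,z,z')+\eta(T-t)+(t-s)^2/\varepsilon$. The maximum of $u(t,z)-v(s,z')-\Theta$ exceeds $\eta$. At every maximum point, therefore,
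$$u(t,z)>v(s,z')+\eta,\qquad\mathsf d(z,z')\le\rho,\qquad(t-s)^2\le2M\varepsilon.$$
In particular $u(t,z)>-M$ and $v(s,z')<M$. For small $\varepsilon$, all maximum points have $t,s<T$, since otherwise a limit point would violate (5).

*Reduction to finite dimension.* Suppose $\Psi$ depends only on the first $n$ coordinates $\Pi z$ and $\Pi z'$. On $\mathcal O=[0,T]\times\Pi E$ define
$$U_1(t,x)=\max_{\Pi z=x}u(t,z),\qquad U_2(s,x')=\min_{\Pi z'=x'}v(s,z').$$
Then $U_1$ and $-U_2$ are upper semicontinuous. Apply the Crandall–Ishii lemma at a maximum point $(t,x,s,x')$ of $U_1-U_2-\Theta$, obtaining $X$ and $Y$.

There are points $y_j=(t_j,x_j)\to(t,x)$ with $U_1(y_j)\to U_1(t,x)$, and superjets $(q_j,X_j)$ at $y_j$ converging to $(D_{t,x}\Theta,X)$. Let $z_j$ attain $U_1(y_j)$. For large $C_j$, subtracting the polynomial
$$q_j\cdot(y-y_j)+\tfrac12(X_j+\mathrm{Id}/j)(y-y_j)\cdot(y-y_j)+C_j|y-y_j|^4$$
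from $U_1$ produces a global maximum at $y_j$. Composed with $\Pi$, it is a test function for $u$ at $(t_j,z_j)$. Along a subsequence $z_j\to z$, and upper semicontinuity forces $u(t,z)=U_1(t,x)$.

We pass to the limit in the subsolution inequality, and argue likewise for $v$. This gives a maximum point $(t,z,s,z')$ of $u-v-\Theta$ with
$$\partial_t\Theta+H(t,z,u(t,z),\xi)\ \ge\ 0\ \ge\ -\partial_s\Theta+H(s,z',v(s,z'),\xi'),\tag{7}$$
where, summing over spatial indices $i,j\le n$,
$$\xi(a)=\beta_i(t,z,a)\,\partial_{x_i}\Psi+\tfrac12(\Sigma_i\cdot\Sigma_j)(t,z,a)\,X_{ij},$$
$$\xi'(a)=-\beta_i(s,z',a)\,\partial_{x'_i}\Psi+\tfrac12(\Sigma_i\cdot\Sigma_j)(s,z',a)\,Y_{ij}.$$

For each noise component $l\le m$, evaluate the matrix inequality on the vector
$$\big(0,(\Sigma_i^l(t,z,a))_{i\le n},\,0,(\Sigma_i^l(s,z',a))_{i\le n}\big),$$
and sum over $l$. The function $\Psi$ does not depend on $\varepsilon$, and $|t-s|\to0$. So, uniformly in $a$,
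$$\xi(a)-\xi'(a)\le\mathbb L^a\Psi(t,z,z')+o(1)\qquad(\varepsilon\to0).$$
Now (7), (3) and (6) give
$$0\le\partial_t\Psi-\eta+\max_A(\mathbb L^a\Psi)^++\omega(2\rho)+o(1)\le-\eta+\omega(2\rho)+o(1).$$
This contradicts (5). ∎

**Proof of (b).** Fix $(t_0,z_0)$ with $t_0<T$. Let $c$ be the common value of $\mathbb E g(Z_T)$ for solutions starting there, or any number if there is no solution. Lemma 3 on $[t_0,T]$ gives $\psi$ with $\psi(T,\cdot)>g$, $\psi(t_0,z_0)<c+\varepsilon$, and $\partial_t\psi+\mathcal L\psi<0$ for $t\ge t_0$.

The last inequality persists for $t$ near $t_0$. Add to $\psi$ a large multiple of a smooth function of $t$ that vanishes on $[t_0,T]$ and has negative derivative before $t_0$. The inequality then holds on all of $[0,T]\times E$. So $u-\psi$ can attain its maximum only at time $T$, where it is negative. Hence $u(t_0,z_0)\le c$. Symmetrically, $v(t_0,z_0)\ge c$. ∎

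## 4. Pathwise uniqueness for the controlled filter

Fix a sequence $(\theta_i)\subset C_c^\infty(\mathbb R^d)$ that is dense in $C_c^2$ for the $C_b^2$ norm. The coordinates $z_i=\mu(\theta_i)$ embed $(S_N,\mathcal W_1)$ in $\mathbb R^{\mathbb N}$. With $\beta_i=\mu(\mathcal A^a\theta_i)$ and $\Sigma_i=\Sigma^a\theta_i$, we are in the setting of §2.2.

**Proposition 4.** *Under (A), condition (PU) holds on every $S_N$.*

We first consider a linear equation with predictable random coefficients: for $\theta\in C_b^2$,
$$d\rho_t(\theta)=\rho_t\big(b\cdot\nabla\theta+\tfrac12(\sigma\sigma^*+\gamma\gamma^*):D^2\theta\big)\,dt+\rho_t(k\theta+\gamma^*\nabla\theta)\cdot dW_t.\tag{8}$$
Here $k_t(x)\in\mathsf H$, $\gamma_t(x):\mathsf H\to\mathbb R^d$, and $\sigma_t(x):\mathsf H'\to\mathbb R^d$ for a separable Hilbert space $\mathsf H'$. Operators carry the Hilbert–Schmidt norm. The next lemma follows the method of Kurtz and Xiong [14].

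**Lemma 5.** *Suppose the coefficients of (8) are bounded and Lipschitz in $x$, with deterministic constants. Let $\rho$ be a continuous adapted probability-valued solution with deterministic initial density $\rho_0\in L^2$. On an auxiliary space with expectation $\mathbb E'$, take $X_0\sim\rho_0$ and an independent cylindrical Brownian motion $B$ on $\mathsf H'$. On the product space solve*
$$dX=(b-\gamma k)(X)\,dt+\sigma(X)\,dB+\gamma(X)\,dW,\qquad dR=R\,k(X)\cdot dW,\quad R_0=1.$$
*Then $\rho_t=\mathbb E'[R_t\delta_{X_t}]$ almost surely, for each $t$.*

*Proof.* By Itô's formula and the stochastic Fubini theorem, $\tilde\rho_t=\mathbb E'[R_t\delta_{X_t}]$ solves (8). Also $\sup_t\mathbb E\tilde\rho_t(1)^2<\infty$. Let $\zeta$ be $\rho$, $\tilde\rho$ or $\rho-\tilde\rho$, and let $G_\varepsilon$ be the Gaussian density with covariance $\varepsilon\,\mathrm{Id}$.

Apply Itô's formula to $(G_\varepsilon*\zeta_t)(z)^2$, take expectations and integrate in $z$. Add to the drift the nonnegative term $\int|\zeta_s(\sigma^*\nabla G_\varepsilon(z-\cdot))|^2dz$. This gives
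$$\mathbb E\|G_\varepsilon*\zeta_t\|_2^2\le\|\zeta_0\|_2^2+\int_0^t\mathbb E\iint Q_s(x,y)\,\zeta_s(dx)\zeta_s(dy)\,ds.$$
Writing $\Delta c=c(x)-c(y)$, and evaluating $G=G_{2\varepsilon}$ at $x-y$,
$$Q=k(x)\cdot k(y)\,G+\big(\Delta b+\gamma(x)k(y)-\gamma(y)k(x)\big)\cdot\nabla G+\tfrac12(\Delta\sigma\Delta\sigma^*+\Delta\gamma\Delta\gamma^*):D^2G.$$
Thus $|Q|\le C(1+|x-y|^2/\varepsilon)^2G_{2\varepsilon}\le CG_{4\varepsilon}$, with $C$ independent of $\varepsilon$. The double integral is therefore at most $C\|G_{2\varepsilon}*|\zeta_s|\|_2^2\le C\|G_\varepsilon*|\zeta_s|\|_2^2$.

For $\zeta=\rho$ and $\zeta=\tilde\rho$, Gronwall's lemma and $\varepsilon\to0$ give densities with $\sup_t\mathbb E\|\zeta_t\|_2^2<\infty$. For $\zeta=\rho-\tilde\rho$, letting $\varepsilon\to0$ now gives $\mathbb E\|\zeta_t\|_2^2\le C\int_0^t\mathbb E\|\zeta_s\|_2^2ds$. Hence $\zeta=0$. ∎

**Proof of Proposition 4.** Let $\pi^1,\pi^2$ be solutions as in (PU). Evaluate $b,\sigma,\gamma$ and $h-\pi_t^i(h)$ at $(t,x,\pi^i_t,\alpha_t(r))$. Average the first over $r$, and regard the others as functions of $r$. This gives random fields $b^i,\sigma^i,\gamma^i,k^i$, each satisfying
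$$|c^i_t(x)-c^j_t(y)|\le C\big(|x-y|+\mathcal W_1(\pi_t^i,\pi_t^j)\big),\qquad|c_t^i(x)|\le C\langle x\rangle.\tag{9}$$
By density and a cutoff argument, $\pi^i$ solves (8) with these coefficients for all $\theta\in C_b^2$. Write $\mathcal A^i$ for the second-order operator in its drift. Below, $C$ does not depend on the parameter $\delta\in(0,1)$.

*Step 1: regularization.* We use a smoothing of the kind found in proofs of superposition principles [15, 22]. Fix $i,t,\omega$ and drop them from the notation. Let $\chi(y)=y/\langle\delta y\rangle$. Let $Y\sim\pi$, let $U$ be independent of $Y$ with density proportional to $e^{-\langle x\rangle}$, and put $\hat Y=\chi(Y)+\delta U$. Denote the law of $\hat Y$ by $\hat\pi$. If $\mathsf n$ is the density of $\delta U$, the conditional mean of $f(Y)$ given $\hat Y=x$ is
$$f^\sharp(x)=\frac{\int f(y)\,\mathsf n(x-\chi(y))\,\pi(dy)}{\int\mathsf n(x-\chi(y))\,\pi(dy)}.$$
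The map $\chi$ is bounded, and $\log\mathsf n$ has bounded first and second derivatives. Hence $\|f^\sharp\|_{C_b^2}\le C_\delta\,\pi(|f|)$.

Test the equation for $\pi$ with $y\mapsto\int\theta(\chi(y)+x)\mathsf n(x)dx$. This shows that $\hat\pi$ solves (8) with $\mathsf H'=\mathsf H\oplus\mathbb R^d$ and
$$\hat b=(\mathcal A\chi)^\sharp,\qquad\hat k=k^\sharp,\qquad\hat\gamma=(D\chi\,\gamma)^\sharp,\qquad\hat\sigma=\big((D\chi\,\sigma)^\sharp,\sqrt{\mathsf r}\big),$$
where $\mathsf r$ is the sum of the conditional covariances $(ff^*)^\sharp-f^\sharp(f^\sharp)^*$ for $f=D\chi\,\sigma$ and $f=D\chi\,\gamma$.

The square root of a nonnegative $C_b^2$ matrix field is Lipschitz, with a constant controlled by its $C_b^2$ norm [21, Thm 5.2.3]. So Lemma 5 applies to $\hat\pi$. Also $D\chi$ is a contraction, so $|\hat\gamma|\le\sup|\gamma|$.

Identify $\sigma$ with $(\sigma,0)$, and let $e(x)=\sum_{c\in\{b,\sigma,\gamma,k\}}|\hat c(x)-c(x)|^2$. By the bias–variance identity, $\hat\pi(e)$ is at most the mean of
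$$|\mathcal A\chi(Y)-b(\hat Y)|^2+|(D\chi\,\sigma)(Y)-\sigma(\hat Y)|^2+|(D\chi\,\gamma)(Y)-\gamma(\hat Y)|^2+|k(Y)-k(\hat Y)|^2.$$
With $\tau_\delta(y)=\langle y\rangle\min(1,\delta\langle y\rangle)$, direct differentiation gives
$$\delta+|\chi(y)-y|+\langle y\rangle|D\chi(y)-\mathrm{Id}|+\langle y\rangle^2|D^2\chi(y)|\le C\tau_\delta(y).$$
Put $\epsilon_t=(\pi_t^1+\pi_t^2)(\tau_\delta^2)$. Using (9), we obtain
$$\hat\pi_t^i(e_t^i)+\mathcal W_1(\hat\pi_t^i,\pi_t^i)^2\le C\epsilon_t,\qquad\hat\pi^i_t(\langle x\rangle^2)\le C.\tag{10}$$
Moreover $\epsilon_t\le2N$, and $\epsilon_t\to0$ as $\delta\to0$ for every $(t,\omega)$.

*Step 2: a cost for weighted particles.* Represent $\hat\pi^i$ by $(X^i,R^i)$ as in Lemma 5, using the same $X_0$ and $B$ for $i=1,2$. Set $\Delta=X^1-X^2$, $q(x)=e^{-|x|^2}$, and
$$J=\frac{2R^1R^2}{R^1+R^2},\qquad\mathsf c=R^1+R^2-2Jq(\Delta)=\frac{(R^1-R^2)^2}{R^1+R^2}+2J\big(1-q(\Delta)\big).$$
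This is a variant of the Hellinger–Kantorovich cost [16], with the harmonic mean in place of the geometric mean. We will use $\min_iR^i\le J\le2\min_iR^i$.

For every $1$-Lipschitz $f$ with $f(0)=0$,
$$|R^1f(X^1)-R^2f(X^2)|\le C\sqrt{\mathsf c}\,\big(R^1\langle X^1\rangle^2+R^2\langle X^2\rangle^2\big)^{1/2}.$$
If $|\Delta|>1$, this follows from $\mathsf c\ge(1-e^{-1})(R^1+R^2)$. If $|\Delta|\le1$ and, say, $R^1\ge R^2$, bound the left side by $(R^1-R^2)|X^1|+R^2|\Delta|$. Then use $(R^1-R^2)^2\le2R^1\mathsf c$ and $R^2|\Delta|^2\le\mathsf c$.

Kantorovich duality, the Cauchy–Schwarz inequality and (10) now give
$$\mathcal W_1(\pi_t^1,\pi_t^2)^2\le C(\mathbb E'\mathsf c_t+\epsilon_t).\tag{11}$$

*Step 3: Gronwall's lemma.* Write $\hat c^i=\hat c^i(X^i)$, $\Delta c=\hat c^1-\hat c^2$ and $\lambda=R^1/(R^1+R^2)$. Itô's formula gives
$$dJ=J\big((1-\lambda)\hat k^1+\lambda\hat k^2\big)\cdot dW-J\lambda(1-\lambda)|\Delta k|^2dt.$$
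Consequently the drift of $Jq(\Delta)$ is $J$ times
$$-\lambda(1-\lambda)|\Delta k|^2q+\nabla q\cdot\Big(\Delta b-\big(\lambda\hat\gamma^1+(1-\lambda)\hat\gamma^2\big)\Delta k\Big)+\tfrac12D^2q:(\Delta\sigma\Delta\sigma^*+\Delta\gamma\Delta\gamma^*).$$
The observation function enters only through $\Delta k$. By (A), either $\hat\gamma^i$ is bounded uniformly in $\delta$, or $\Delta k=0$.

By (9), $|\Delta c|^2\le C(|\Delta|^2+\Upsilon)$, where
$$\Upsilon=\mathcal W_1(\pi^1,\pi^2)^2+e^1(X^1)+e^2(X^2).$$
The absolute value of the drift is therefore at most
$$CJq(\Delta)(1+|\Delta|^2)(|\Delta|^2+\Upsilon)\le CJ(1-q(\Delta))+CJ\Upsilon\le C(\mathsf c+J\Upsilon).$$
Since $J\le2R^i$ for both $i$, (10) and (11) give $\mathbb E'[J\Upsilon]\le C(\mathbb E'\mathsf c+\epsilon)$.

For fixed $\delta$ the coefficients are bounded, so all stochastic integrals above are martingales, as are $R^1$ and $R^2$. Since $\mathsf c_0=0$,
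$$\mathbb E\mathbb E'\mathsf c_t\le C\int_0^t(\mathbb E\mathbb E'\mathsf c_s+\mathbb E\epsilon_s)\,ds.$$
Apply Gronwall's lemma and let $\delta\to0$. Dominated convergence and (11) give $\pi^1_t=\pi^2_t$ almost surely for each $t$. Continuity of paths completes the proof. ∎

## 5. Proof of comparison and continuity

Let $\vartheta$ be smooth with $0\le\vartheta\le1$, equal to $0$ for $|x|\le1$ and to $1$ for $|x|\ge2$. Put $V_R=V\vartheta(\cdot/R)$. Then $\sup_{R\ge1}\|V_R\|<\infty$, and $\mu(V_R)\to0$ as $R\to\infty$ for each $\mu\in S$. The next lemma uses an iteration of Borwein–Preiss type [5].

**Lemma 6.** *Let $u$ be a subsolution and $\varphi$ a test function. Suppose that $f=u-\varphi$ is bounded above, and that $\mu(V)$ is bounded on $\{f>\sup f-\eta\}$ for some $\eta>0$. Then $f$ has a maximizing sequence $y_j=(t_j,\mu_j)$ such that, for each $j$, either $t_j=T$ or $\mathcal E[\varphi](y_j,u(y_j))\ge-1/j$.*

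*Proof.* Fix $\varepsilon\in(0,\eta)$ and put $f_0=f$. Given $f_{n-1}$, choose a point $(s_n,\nu_n)$ where it is within $\varepsilon4^{-n}$ of its supremum. Choose $R_n\ge n$ with $\nu_l(V_{R_n})\le2^{-n}$ for all $l\le n$. Set $f_n=f_{n-1}-\varepsilon2^{-n}\mu(V_{R_n})$.

The locally finite sum $w=\varepsilon\sum_n2^{-n}V_{R_n}$ satisfies $\|w\|\le C\varepsilon$. For $f_\infty=f-\mu(w)$ we have
$$f_\infty(s_n,\nu_n)\ge\sup f_{n-1}-3\varepsilon4^{-n},\qquad f_\infty\le\sup f_{n-1}-\varepsilon2^{-n}\mu(V_{R_n}).$$
So along any maximizing sequence for $f_\infty$, $\limsup\mu(V_{R_n})\le3\cdot2^{-n}$ for every $n$. Such a sequence has uniformly integrable $p$-th moments, hence is relatively compact in $S$.

Thus $f_\infty$ attains its maximum at a point $y=(t,\mu)$, and $f(y)\ge\sup f-\varepsilon$. If $t<T$, test $u$ with $\varphi+\mu(w)$. By (1) and (3), $\mathcal E[\varphi](y,u(y))\ge-C\varepsilon$. Let $\varepsilon\to0$. ∎

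**Proof of Theorem 1, parts 1 and 2.**

*Step 1: localization.* Put $C_1=C_0\|V\|$ and $\ell=\kappa e^{C_1(T-t)}\mu(V)$, with $\kappa>0$. By (1), $\partial_t\ell+\max_A|\mathcal L\ell|\le0$. By (3), $u-\ell$ is a subsolution and $v+\ell$ a supersolution. We rename them $u$ and $v$.

There is now $M>0$ with $u\le M$ and $v\ge-M$. For every sufficiently large $N$,
$$u\le-M-1,\qquad v\ge M+1\qquad\text{when }\mu\notin E:=S_N.$$
Let $\bar u$ and $\underline v$ be the upper and lower semicontinuous envelopes of the restrictions of $u$ and $v$ to $[0,T]\times(E,\mathcal W_1)$. We check the hypotheses of Theorem 2(a) for them.

*Step 2: the inequalities.* Let $\phi$ be a smooth function of $t,z_1,\dots,z_{n_0}$. Suppose that $\bar u-\phi$ has maximum $0$ at $y_0=(t_0,\mu_0)$, with $t_0<T$ and $\bar u(y_0)>-M$. For $n\ge n_0$ put
$$\varrho_n=(t-t_0)^2+\sum_{i\le n}\big(\mu(\theta_i)-\mu_0(\theta_i)\big)^2,\qquad\phi_n=\phi+\Lambda\varrho_n^2.$$
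Choose $\Lambda>0$ so large that $\phi_n\ge-M$ on $[0,T]\times S$. Then $u-\phi_n\le-1$ off $E$, $u-\phi_n\le-\Lambda\varrho_n^2$ on $E$, and $\sup(u-\phi_n)=0$.

The sequence given by Lemma 6 therefore eventually lies in $[0,T)\times E$. Along it, $\varrho_n\to0$ and $u\to\bar u(y_0)$. The terms $\partial_t(\varrho_n^2)$ and $\mathcal L(\varrho_n^2)$ also tend to $0$. A diagonal choice gives $y_n\to y_0$ in $[0,T]\times(E,\mathcal W_1)$ with
$$u(y_n)\to\bar u(y_0),\qquad\liminf_n\mathcal E[\phi](y_n,u(y_n))\ge0.$$
By continuity, $\mathcal E[\phi](y_0,\bar u(y_0))\ge0$. The argument for $\underline v$ is symmetric.

*Step 3: the terminal values.* By the Stone–Weierstrass theorem, there is a cylindrical $\phi(\mu)$ with $0\le\phi-\max(g,-M)\le\varepsilon$ on $E$. After a smooth truncation we may assume $\phi\ge-M-1$ on $S$. Take $\Lambda>0$ larger than the maximum of $H(y,-M,\mathcal L\phi(y))$ over $[0,T]\times E$.

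At any point where $u>\phi+\Lambda(T-t)$, we have $\mu\in E$, $t<T$ and $u>-M$. On this set, $\mathcal E[\phi+\Lambda(T-t)](y,u(y))$ is bounded above by a negative constant. By Lemma 6, the set is empty.

Hence $\bar u(T,\cdot)\le\max(g,-M)$, and symmetrically $\underline v(T,\cdot)\ge\min(g,M)$. Together with $\bar u\le M$ and $\underline v\ge-M$, this gives $\bar u(T,\cdot)\le\underline v(T,\cdot)$.

*Step 4: conclusion.* Theorem 2(a) and Proposition 4 give $\bar u\le\underline v$. For the original functions, this yields $u-\ell\le v+\ell$ everywhere. Letting $\kappa\to0$ proves part 1.

For part 2, take $u=v$, fix $N'$, and choose $N\ge N'$ above. The inequality between the envelopes bounds the oscillation of $u$ at each point of $[0,T]\times(S_{N'},\mathcal W_1)$ by $2\kappa e^{C_1T}N'$. Let $\kappa\to0$. ∎

## 6. Proof of existence

Now $\mathbb X=\mathbb R^d$. We use Ishii's form of Perron's method [7, §4].

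**Lemma 7.** *If a test function $\varphi(t,\cdot)$ attains its maximum over $S$ at $\mu$, then $\mathcal L^a\varphi(t,\mu)\le0$ for all $a$.*

*Proof.* Freeze the coefficients at $(t,\mu,a)$. Let $k:\mathbb R^d\to\mathbb R^m$ be bounded and Borel with $\mu(k)=0$. Let $\xi,\xi'$ be independent and uniform on $\{\pm1\}^m$. For small $\varepsilon$ define $\mu_\varepsilon^\xi\in S$ by
$$\mu_\varepsilon^\xi(f)=\mathbb E_{\xi'}\int f\big(x+\varepsilon(\sigma\xi'+\gamma\xi)+\varepsilon^2(b-\gamma k)\big)(1+\varepsilon k\cdot\xi)\,\mu(dx).$$
For $\theta\in C_c^\infty$ and $\|w\|<\infty$, Taylor's formula and dominated convergence give
$$\mu_\varepsilon^\xi(\theta)=\mu(\theta)+\varepsilon\,\mu(k\theta+\gamma^\top\nabla\theta)\cdot\xi+O(\varepsilon^2),$$
$$\mathbb E\mu_\varepsilon^\xi(w)=\mu(w)+\varepsilon^2\mu(\mathcal A^aw)+o(\varepsilon^2).$$
So the nonpositive quantity $\varepsilon^{-2}(\mathbb E\varphi(t,\mu_\varepsilon^\xi)-\varphi(t,\mu))$ converges to $\mathcal L^a\varphi$, with $k$ in place of $h-\mu(h)$. Finally let $k\to h-\mu(h)$ in $L^1(\mu)$. ∎

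It follows that a test function $\psi$ with $\mathcal E[\psi](y,\psi(y))\ge0$ satisfies the subsolution inequality at $y$. Indeed, if $\psi-\varphi$ is maximal at $y$ and $t<T$, then $\partial_t\psi\le\partial_t\varphi$ and $\mathcal L\psi\le\mathcal L\varphi$ there. The symmetric statement holds for supersolutions.

**Barriers.** Choose $C_\kappa\ge0$ with $|g|+|H(y,0,0)|\le C_\kappa+\kappa\mu(V)$. By (1) and (3),
$$C_\kappa(1+T-t)+\kappa e^{(C_1+1)(T-t)}\mu(V)$$
is a supersolution, and its negative is a subsolution.

Next fix $\mu_0$ and $\varepsilon>0$, and put $\kappa=\varepsilon/\mu_0(V)$. Choose $N\ge\mu_0(V)$ such that $g-\kappa\mu(V)\le g(\mu_0)-1$ off $S_N$. Choose a cylindrical $\phi(\mu)\ge g(\mu_0)-1$ with $0\le\phi-\max(g,g(\mu_0))\le\varepsilon$ on $S_N$. For $\Lambda\ge C_1$, the function $\psi=\phi+\kappa e^{\Lambda(T-t)}\mu(V)$ satisfies
$$\psi(T,\cdot)\ge g,\qquad\psi(T,\mu_0)\le g(\mu_0)+2\varepsilon,\qquad\mathcal E[\psi](y,\psi(y))\le\big(C-\kappa(\Lambda-C_1)\big)\mu(V),$$
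with $C$ independent of $\Lambda$. So $\psi$ is a supersolution for large $\Lambda$. Lower barriers are built symmetrically.

Let $U$ be the supremum of all subsolutions, and let $U^*,U_*$ be its semicontinuous envelopes on $[0,T]\times S$. Comparison with the barriers gives $|U^*|+|U_*|\le o(V)$ and $U^*(T,\cdot)=U_*(T,\cdot)=g$.

**A localizing function.** Let $\mathcal N$ be a neighbourhood of $y_0=(t_0,\mu_0)$ on which $t<T$ and $\mu(V)$ is bounded. For every $\eta>0$ there is a test function $\varrho$ with
$$\varrho(y_0)<0,\qquad\varrho\ge0\text{ off }\mathcal N,\qquad|\varrho|+|\partial_t\varrho|+\max_A|\mathcal L\varrho|\le\eta\text{ on }\mathcal N.\tag{12}$$
To construct it, note that the maps $\mu(\theta_i)$ and $\mu(V)$ generate the topology of $S$. So, for some $n$ and $r\in(0,1)$, $\mathcal N$ contains all points with
$$|t-t_0|<r,\qquad|(\mu-\mu_0)(\theta_i)|<r\ \ (1\le i\le n),\qquad|(\mu-\mu_0)(V)|<2r.$$
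Choose $R$ with $\mu_0(V_R)<r^2$, and put $\theta_0=V-V_R\in C_c^\infty$. By (1), a small positive multiple of
$$(t-t_0)^2+\sum_{i=0}^n\big(\mu(\theta_i)-\mu_0(\theta_i)\big)^2+\mu(V_R)-r^2$$
satisfies (12).

**$U^*$ is a subsolution.** Otherwise, for some $\varphi$, the function $U^*-\varphi$ has maximum $0$ at a point $y_0$ with $t_0<T$ and $\mathcal E[\varphi](y_0,\varphi(y_0))<0$. Choose $\eta$ and $\mathcal N$ so that $\mathcal E[\varphi](y,\varphi(y)-\eta)\le-2\eta$ on $\mathcal N$, and take $\varrho$ from (12).

Since $\varrho(y_0)<0$, some subsolution $u$ has $0<\sup(u-\varphi-\varrho)\le\eta$. The set where $u>\varphi+\varrho$ lies in $\mathcal N$, and on it $\mathcal E[\varphi+\varrho](y,u(y))\le-\eta$. This contradicts Lemma 6. Hence $U^*$ is a subsolution, and so $U=U^*$.

**$U_*$ is a supersolution.** Otherwise, for some $\varphi$, the function $U_*-\varphi$ has minimum $0$ at a point $y_0$ with $t_0<T$, and $\mathcal E[\varphi](y,\varphi(y)+\eta)\ge2\eta$ on some $\mathcal N$. Take $\varrho$ from (12) and put $\psi=\varphi-\varrho$.

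Then $\psi\le U$ off $\mathcal N$, and $\mathcal E[\psi](y,\psi(y))\ge\eta$ on $\mathcal N$. A test function touching $\max(U,\psi)$ from above touches either $U$, or $\psi$ at a point of $\mathcal N$. So $\max(U,\psi)$ is a subsolution. Since $\psi(y_0)>U_*(y_0)$, it exceeds $U$ somewhere, contradicting the definition of $U$.

Comparison now gives $U^*\le U_*$. Thus $U$ is a solution, and it is unique by part 1. This completes the proof of Theorem 1. ∎
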